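\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\bS}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\vel}{\mathsf v}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Arg}{Arg}
\let\Re\undefined\DeclareMathOperator{\Re}{Re}
\let\Im\undefined\DeclareMathOperator{\Im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Soliton resolution in $L^2$ for ILW and KdV]{Soliton resolution in $L^2$ for the intermediate long wave and Korteweg--de Vries equations}
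\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $L^2(\R)$ solution of the intermediate long wave equation resolves into solitons, one for each negative eigenvalue of the Lax operator, and a remainder that tends to zero uniformly on unit intervals. No smallness, weighted decay, or spectral assumption is made, and there may be infinitely many solitons. The same theorem holds for every $L^2(\R)$ solution of the Korteweg--de Vries equation. We do not solve an inverse scattering problem. Instead we show that every weak limit of space-time translates of a solution is reflectionless.
\end{abstract}

\maketitle

\section{Introduction}

Let $D=-i\partial_x$. The intermediate long wave equation of depth $h>0$ is
\begin{equation}\tag{ILW}
\partial_tq=\partial_x\bigl(\Lambda q-\tfrac1hq-q^2\bigr),\qquad \Lambda=D\coth(hD),
\end{equation}
for a real function $q(t,x)$ on $\R\times\R$. Its Lax operator is $L_q=D+\frac1{2h}(e^{-2hD}-1)-q$. Its solitons \cite{Jo} are $Q_\kappa(x-c(\kappa)t)$, $0<\kappa<\pi$, where
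\[
Q_\kappa(x)=\frac{\kappa\sin\kappa}{h\,(\cosh(\kappa x/h)+\cos\kappa)},\qquad c(\kappa)=\frac{1-\kappa\cot\kappa}{h}.
\]
We parametrize negative eigenvalues by the decreasing bijection
\[
\la(\kappa)=\tfrac1{2h}\bigl[\kappa\cot\kappa-1+\log\tfrac{\sin\kappa}{\kappa}\bigr],\qquad (0,\pi)\to(-\infty,0).
\]
The shallow-water limit of (ILW) is
\begin{equation}\tag{KdV}
\partial_tq=-q'''-6qq'.
\end{equation}
For this equation $L_q=D^2-q$, $Q_\kappa=2\kappa^2\sech^2(\kappa x)$, $c(\kappa)=4\kappa^2$ and $\la(\kappa)=-\kappa^2$, with $\kappa>0$. Both equations are globally well-posed in $L^2(\R)$ \cite{Bo,CLOP,IS}.

The soliton resolution conjecture asserts that solutions split into solitons and decaying radiation. We prove it for all $L^2$ data. Write $\|\cdot\|$ for the $L^2(\R)$ norm and $\|r\|_\ul=\sup_y\|r\|_{L^2(y,y+1)}$.

\begin{theorem}\label{T}
Let $q$ solve \textup{(ILW)} or \textup{(KdV)} with real initial data $q_0\in L^2(\R)$. The negative eigenvalues of $L_{q(t)}$ are simple and independent of $t$. Write them as $\la(\kappa_1)<\la(\kappa_2)<\cdots$ and let $J_*\in\{0,1,\dots,\infty\}$ be their number. Let $\psi_j(t)$ be normalized eigenfunctions and $x_j(t)=\int x|\psi_j(t,x)|^2dx$. Then
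\[
x_j(t)/t\to c(\kappa_j)\qquad\text{as }t\to+\infty .
\]
Moreover, there is a nondecreasing integer-valued function $J(t)\to J_*$, equal to $J_*$ if $J_*<\infty$, such that
\[
q(t,x)=\sum_{j\le J(t)}Q_{\kappa_j}(x-x_j(t))+r(t,x),
\]
where, as $t\to+\infty$,
\begin{enumerate}
\item[(i)] $\|r(t)\|_\ul\to0$;
\item[(ii)] $\|r(t)\|_{L^2(x>\eps t)}\to0$ for every $\eps>0$;
\item[(iii)] $\|r(t)\|^2\to\|q_0\|^2-\sum_j\|Q_{\kappa_j}\|^2$;
\item[(iv)] if $q_0\in H^1$, then $\|r(t)\|_{L^p(\R)}\to0$ for all $2<p\le\infty$.
\end{enumerate}
\end{theorem}

The symmetry $q(t,x)\mapsto q(-t,-x)$ gives the corresponding statement as $t\to-\infty$. By a $J$-soliton we mean a solution that is asymptotic in $L^2$, as $t\to+\infty$, to a sum of $J$ solitons with distinct speeds.

\begin{corollary}\label{C}
\textup{(a)} For \textup{(ILW)}, every real $q_0\in L^2$ satisfies the sharp Lieb--Thirring inequality
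\[
\tfrac2h\sum_j\kappa_j(1-\kappa_j\cot\kappa_j)\le\|q_0\|^2 .
\]
Equality holds if and only if $\|r(t)\|\to0$.

\textup{(b)} Multisolitons are asymptotically stable in $L^2$. Precisely, let $q_*$ be the initial value of a $J$-soliton and let $\eps>0$. If $\|q_0-q_*\|$ is small enough, then $J_*\ge J$, the parameters $\kappa_1,\dots,\kappa_J$ are within $\eps$ of those of $q_*$, and $r^J=q-\sum_{j\le J}Q_{\kappa_j}(\cdot-x_j)$ satisfies
\[
\limsup_{t\to\infty}\|r^J(t)\|\le\eps,\qquad \lim_{t\to\infty}\|r^J(t)\|_{L^2(x>\eps t)}=0.
\]
\end{corollary}

We do not obtain a decay rate or an asymptotic profile for $r$. Nor do we claim that $x_j(t)-c(\kappa_j)t$ converges. For (KdV) this can fail even for $H^1$ data close to a soliton \cite{MM}.

\subsection*{Previous results}
For (ILW), soliton resolution was, to our knowledge, open even for $C_c^\infty$ data. Even asymptotic stability of solitons is listed as unknown in the survey \cite{Sa}. Albert and Bona \cite{AB} proved orbital stability of solitons, and Lu and Tian \cite{LT} treat Lyapunov stability of $n$-solitons in $H^{n/2}$. Mu\~noz, Ponce and Saut \cite{MPS} proved decay in certain space-time regions by virial arguments. Ifrim and Saut \cite{IS} proved dispersive decay for small localized data on long finite time intervals. A formal inverse scattering scheme is due to Kodama, Ablowitz and Satsuma \cite{KAS}. Perry and Wu \cite{PW} recently made the direct problem rigorous, mostly for small decaying potentials, including finiteness and simplicity of the discrete spectrum. They leave the inverse problem open. Killip, Vi\c san and Wu \cite{KVW} expressed the transmission coefficient as a ratio of determinants. Their paper is our starting point.

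For (KdV), soliton resolution for rapidly decaying data is classical, with much finer asymptotics than ours \cite{DVZ,ES,GT}. Eckhardt \cite{Ec} treated integrable reflectionless data. For data in unweighted spaces, the results we know of concern neighborhoods of solitons or multisolitons \cite{AMV,MM,MMT,MV}.

For the Benjamin--Ono equation ($h=\infty$), Gassot, G\'erard and Miller \cite{GGM} proved soliton resolution for data in weighted spaces. Badreddine, Killip and Vi\c san \cite{BKV} described all $L^2$ solutions in bounded windows moving at constant speed. Both works use G\'erard's explicit formula, for which no analogue is known for (ILW).

\subsection*{Method}
Following \cite{KVW}, we conjugate resolvents by $e^{\pm\pi x/h}$. For every $L^2$ potential this yields two inverses $V_\pm(\la)$ of $L_q-\la$ that behave like the Volterra inverses of a second order ODE. Integrating their difference over a set $A$ of energies gives an operator $\Sigma$ with three properties.
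\begin{itemize}
\item The flow acts on $\Sigma$ by unitary conjugation.
\item $\Sigma$ depends locally on $q$.
\item For $q\in C_c^\infty$, its norm is at most $\sup_A1/|\mathfrak t|$, where $\mathfrak t$ is the transmission coefficient.
\end{itemize}
We test $\Sigma$ on a wave packet placed anywhere at a large time, and move the packet back to time zero with the Lax propagator. For all but a discrete set of energies, the packet lands far from the origin. There $q_0$ is small in $L^2$, and hence nearly transparent. This shows that all weak limits of translates of the solution are reflectionless (Section~\ref{S:refl}). A reflectionless potential with at most one negative eigenvalue is zero or a soliton (Section~\ref{S:rigid}). Finally, different bound states move at different speeds, so no limit retains two of them (Section~\ref{S:bound}).

That limit points should be reflectionless is suggested by Remling's theorem on spatial shifts \cite{R1}, which builds on work of Breimesser and Pearson. Kotani \cite{Ko} has a version for the KdV flow with special data, and Remling \cite{R2} raised the question for Toda flows. Our proof is different. The estimate \eqref{entropy} is in the spirit of Deift and Killip \cite{DK}. We also use the averaging idea of the RAGE theorem, the Combes--Thomas argument, and Kato's local smoothing identity in the manner of Martel and Merle \cite{MM}.

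\section{Preliminaries}\label{S:pre}

We treat (ILW) until Section~\ref{S:KdV}. Replacing $q$ by $2h\,q(4h^2t,2hx)$, we take $h=\frac12$. Then
\[
L_q=f(D)-q,\qquad f(\zeta)=\zeta+e^{-\zeta}-1 .
\]
All potentials are real and satisfy $\|q\|\le E$ for a fixed $E$. The letter $I$ denotes a compact subinterval of $(0,\infty)$. Constants $C$ may depend on $E$ and $I$. Inner products are linear in the second entry, $\kb uv$ is the map $g\mapsto\ip vg u$, and
\[
e_\zeta(x)=e^{i\zeta x},\qquad R_q(z)=(L_q-z)^{-1}.
\]
We drop the subscript $q$ when convenient.

Let $\cD$ be the domain of $L_0$, with norm $\|u\|_\cD=\|(L_0+1)u\|\simeq\|u\|_{H^1}+\|e^{-D}u\|$. By the Paley--Wiener theorem, $\cD$ consists of the $H^1$ functions that extend to the Hardy space of the strip $0<\Im x<1$, and $e^{-D}u=u(\cdot+i)$. Let $\cD_1=\{u\in\cD:L_0u\in H^1\}$. The span $\cG$ of the Gaussians $e^{-x^2+bx}$, $b\in\C$, is dense in $\cD$ and in $\cD_1$.

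We use the following known results.

\smallskip\noindent\textbf{(A) Well-posedness} \cite{ABFS,CLOP,IS}. The flow is global and continuous on $L^2$, conserves the $L^2$ norm, and preserves $H^\infty$. By the classical conservation laws, $H^1$ data give orbits bounded in $H^1$. We call a solution \emph{regular} if its initial value lies in $C_c^\infty$.

\smallskip\noindent\textbf{(B) Lax pair} \cite{HKV}. Let $p(\xi)=2\xi f(\xi)-\xi^2$ and
\[
P=ip(D)-i(Dq+qD)+i(\Lambda q).
\]
Then $H^\infty$ solutions satisfy $\partial_tL_q=[P,L_q]$. We use this as an identity of forms on $\cD_1$.

\smallskip\noindent\textbf{(C) Equicontinuity} \cite[Theorem 1.1]{HKV}. The orbits emanating from an $L^2$-bounded and $L^2$-equicontinuous subset of $H^\infty$ form an $L^2$-equicontinuous set. By (A), the orbit of each $L^2$ solution is therefore equicontinuous. In particular, a weakly convergent sequence of its translates converges in $L^2_{\rm loc}$.

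\smallskip\noindent\textbf{(D) Free resolvent and Jost--Pais formula} \cite[\S2, Lemma 2.4, Theorem 1.2]{KVW}. The function $f$ maps the strip $\bS^\pm=\{0<\pm\Im\zeta<2\pi\}$ conformally onto the complement of the two rays $[0,\infty)$ and $\pm2\pi i+[0,\infty)$. Let $Y=e^{2\pi x}$. For $\zeta\in\bS^\pm$ and $z=f(\zeta)$, the following holds as an identity of kernels:
\begin{equation}\label{free}
R_0(z)-Y^{\mp1}R_0(z\mp2\pi i)Y^{\pm1}=\pm\tfrac{i}{f'(\zeta)}\kb{e_\zeta}{e_{\bar\zeta}} .
\end{equation}
Let $q\in C_c^\infty$ and $d(z)=\det_2(1-R_0(z)q)$. For $\zeta\in\bS^+$ with $z=f(\zeta)\notin\sigma(L_q)$, the transmission coefficient satisfies
\begin{equation}\label{JP}
\mathfrak t:=1+\tfrac i{f'(\zeta)}\ip{e_{\bar\zeta}}{(1+qR_q(z))qe_\zeta}=\frac{d(z-2\pi i)}{d(z)}\exp\Bigl(\frac i{f'(\zeta)}\int q\Bigr).
\end{equation}

For $\la>0$, let $\xi_2<0<\xi_1$ be the real roots of $f(\xi)=\la$. As $z\to\la+i0$, the preimages of $z$ in $\bS^+$ and $\bS^-$ tend to $\xi_1$ and $\xi_2$, respectively. For $\la=\la(\kappa)<0$, the preimages are $\xi\pm i\kappa$, where
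\begin{equation}\label{root}
\xi=\log\tfrac{\sin\kappa}\kappa,\qquad\text{and we have}\qquad c(\kappa)=2\xi-2\la .
\end{equation}

\begin{lemma}\label{L:basic}
\textup{(a)} $L_q$ is self-adjoint on $\cD$ and bounded below, with essential spectrum $[0,\infty)$. Moreover $\|u\|_\cD\simeq\|u\|+\|L_qu\|$, and
\begin{gather}
\|gR_q(z)\|_\HS\le C\|g\|\,(1+|z|)/|\Im z|\qquad(g\in L^2),\label{HS}\\
\|R_q(z)-R_0(z)\|=O(|z|^{-3/2})\qquad(\Re z\to-\infty,\ |\Im z|\le2\pi).\label{large}
\end{gather}
\textup{(b)} If $q_n\to q$ in $L^2$, then $L_{q_n}\to L_q$ in norm resolvent sense. If $q_n\rightharpoonup q$ weakly, then $L_{q_n}\to L_q$ in strong resolvent sense.
\end{lemma}

\begin{proof}
For $K\ge1$ we have $\int(f+K)^{-2}d\xi\le C/K$, so $\|g(L_0+K)^{-1}\|_\HS\le CK^{-1/2}\|g\|$. Part (a) and the first claim in (b) follow from the Kato--Rellich and Weyl theorems and the resolvent identity. For the last claim, write $(R_{q_n}-R_q)u=R_{q_n}(q_n-q)R_qu$. Since $R_qu\in C_0(\R)$, Rellich's theorem gives $(q_n-q)R_qu\to0$ in $H^{-1}$. By duality, $R_{q_n}$ is uniformly bounded from $H^{-1}$ to $L^2$.
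\end{proof}

\section{Volterra resolvents}\label{S:V}

Let $X=\{u:e^{2\pi|x|}u\in L^2\}$ and $X'=\{u:e^{-2\pi|x|}u\in L^2\}$. For $q\in L^2$ define
\begin{gather*}
V_\pm(z)=Y^{\mp1}R_q(z\mp2\pi i)Y^{\pm1},\qquad N_\pm(z)=R_q(z)-V_\pm(z),\\
S_q(z)=\tfrac1{2\pi i}\bigl(V_-(z)-V_+(z)\bigr).
\end{gather*}
These are bounded maps $X\to X'$, or equivalently forms on $X$. They are covariant under translations of $q$. The forms $V_\pm$ and $S_q$ are analytic in the whole strip $|\Im z|<2\pi$. For real $\la$ they are bounded uniformly in $q$ and $\la$. Also $V_+(\la)^*=V_-(\la)$, so $S_q(\la)$ is Hermitian. By Lemma~\ref{L:basic}, $\ip u{S_q(\la)v}$ is continuous under weak convergence of $q$.

The function $Y$ has period $i$. So if $v$ and $Y^{\pm1}v$ lie in $\cD$, then $(L_q\pm2\pi i)Y^{\pm1}v=Y^{\pm1}L_qv$. Hence
\begin{equation}\label{left}
V_\pm(z)(L_q-z)v=v\qquad\text{whenever }v,\,Y^{\pm1}v\in\cD .
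\end{equation}

\begin{lemma}\label{L:rank}
For every $q\in L^2$, the form $N_\pm(z)$ has rank at most one whenever $z,z\mp2\pi i\notin\sigma(L_q)$. The negative eigenvalues of $L_q$ are simple.
\end{lemma}

\begin{proof}
Let $V_\pm^0$ correspond to the zero potential. For $q\in C_c^\infty$, the resolvent identity gives $(1+V_\pm q)V^0_\pm=V_\pm$ and $R_0(1+qR)=R$. Thus
\begin{equation}\label{factor}
R-V_\pm=(1+V_\pm q)(R_0-V^0_\pm)(1+qR).
\end{equation}
The middle factor has rank one by \eqref{free}. The rank bound passes to $L^2$ limits. For $\la<0$, the eigenprojection at $\la$ equals $\lim_{z\to\la}(\la-z)N_+(z)$, so it has rank at most one.
\end{proof}

Let $g$ be a bounded Borel function with compact support in $(0,\infty)$. Let $\nu_q(g)\in[0,\infty]$ be the least constant such that
\[
\int|g(\la)|\,|\ip u{S_q(\la)v}|\,d\la\le\nu_q(g)\|u\|\|v\|\qquad(u,v\in X).
\]
If it is finite, the form
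\[
\Sigma_q(g)=\int g(\la)S_q(\la)\,d\la
\]
defines a bounded operator on $L^2$, and $\nu_q(g)=\sup_{|F|\le1}\|\Sigma_q(Fg)\|$.

\begin{lemma}\label{L:calc}
If $\nu_q(g)<\infty$, then $\Sigma_q(Fg)=\Sigma_q(g)F(L_q)=F(L_q)\Sigma_q(g)$ for all bounded Borel $F$. In particular, $\Sigma_q(g)$ vanishes on the singular spectral subspace of $L_q$.
\end{lemma}

\begin{proof}
By \eqref{left}, $S_q(\la)(L_q-z)v=(\la-z)S_q(\la)v$ for $v$ in the core $\cG$. This gives the first identity for $F(\la)=(\la-z)^{-1}$, $z\notin\R$. The general case follows because a complex measure is determined by its Stieltjes transform. The second identity follows by taking adjoints.
\end{proof}

\section{Compactly supported potentials}\label{S:cpt}

\begin{lemma}\label{L:alpha}
Let $q\in C_c^\infty$. Then $\rho(\la;u)=\frac1\pi\Im\ip u{R_q(\la+i0)u}$ exists and is continuous on $(0,\infty)\times X$. There is a continuous function $\alpha_q\ge1$ on $(0,\infty)$ such that
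\begin{gather}
|\ip u{S_q(\la)v}|\le\alpha_q(\la)\,\rho(\la;u)^{1/2}\rho(\la;v)^{1/2},\label{Srho}\\
\int_I\log\alpha_q\,d\la\le C\|q\|^2,\label{entropy}\\
\sup_I\alpha_q\le\exp\bigl(C+C\|q\|_{L^1}^2\bigr).\label{sup}
\end{gather}
Since $\int_0^\infty\rho(\la;u)\,d\la\le\|u\|^2$, it follows that $\nu_q(1_A)\le\sup_A\alpha_q$ for Borel sets $A\subset I$.
\end{lemma}

\begin{proof}
Let $\Re z>0$, $0<\Im z\le1$, and $z=f(\zeta)$ with $\zeta\in\bS^+$. By \eqref{free} and \eqref{factor},
\[
(R-V_+)v=\tfrac i{f'(\zeta)}\,\ell(v)\,(1+V_+q)e_\zeta,\qquad \ell(v):=\ip{e_{\bar\zeta}}{(1+qR)v}.
\]
Substituting the first formula in the second gives
\begin{equation}\label{ell}
a(z)\ell(v)=\ip{e_{\bar\zeta}}{(1+qV_+)v},\qquad a(z):=1-\tfrac i{f'(\zeta)}\ip{e_{\bar\zeta}}{q(1+V_+q)e_\zeta}.
\end{equation}
Taking $v=qe_\zeta$ shows that $a\mathfrak t=1$. The function $a$ extends continuously to $(0,\infty)$. We put $\alpha_q(\la)=|a(\la)|$.

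Fix $\la>0$. Let $\epsilon_j=|f'(\xi_j)|^{-1/2}e_{\xi_j}$ and $\Psi_j=(1+V_+q)\epsilon_j$. Subtracting the two cases of \eqref{free} gives $2\pi S_0=\kb{\epsilon_1}{\epsilon_1}-\kb{\epsilon_2}{\epsilon_2}$. As in \eqref{factor}, $S_q=(1+V_+q)S_0(1+qV_-)$. Hence
\begin{equation}\label{S2}
2\pi S_q(\la)=\kb{\Psi_1}{\Psi_1}-\kb{\Psi_2}{\Psi_2}.
\end{equation}
We have $a=1-i\ip{q\epsilon_1}{\Psi_1}$. Set $b=i\ip{q\epsilon_1}{\Psi_2}$. Then \eqref{S2} gives
\[
(1+V_-q)\epsilon_1=\Psi_1+2\pi iS_q\,q\epsilon_1=\bar a\Psi_1+\bar b\Psi_2 .
\]
Apply $i\ip{q\epsilon_1}{\cdot}$ to both sides. The left side becomes $i\ip{\Psi_1}{q\epsilon_1}=\bar a-1$. The right side becomes $\bar a(1-a)+|b|^2$. Thus $|a|^2=1+|b|^2\ge1$.

We may therefore let $z\to\la+i0$ in \eqref{ell}, obtaining
\[
R(\la+i0)=V_+(\la)+i\kb{\Psi_1}{\Psi_1}+i\tfrac ba\kb{\Psi_1}{\Psi_2}.
\]
Note that $\Im V_+(\la)=-\pi S_q(\la)$. So in the coordinates $\ip{\Psi_j}u$, the forms $2\pi\rho$ and $2\pi S_q$ have matrices
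\[
G=\begin{pmatrix}1&b/a\\ \bar b/\bar a&1\end{pmatrix},\qquad \sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
The Hermitian matrix $G^{-1/2}\sigma_3G^{-1/2}$ has trace $0$ and determinant $-|a|^2$. Its norm is therefore $|a|$, which proves \eqref{Srho}.

By \eqref{JP}, locally uniformly in $\la>0$,
\begin{equation}\label{alphad}
\log\alpha_q(\la)=\lim_{y\downarrow0}\log|d(\la+iy)|-\log|d(\la-2\pi i)|.
\end{equation}
Differentiating in the coupling constant gives an analytic logarithm of $d$ off the real axis:
\[
\log d(z)=-\int_0^1\tau\tr\bigl(R_{\tau q}(z)qR_0(z)q\bigr)\,d\tau .
\]
By \eqref{HS}, $|\log d(z)|\le C\|q\|^2|\Im z|^{-2}$ on bounded sets. Hence the third primitive of $\log d$ based at $z=i$ is $O(\|q\|^2)$ on bounded subsets of the upper half-plane. Choose $F\in C_c^\infty(0,\infty)$ with $F\ge1_I$. Three integrations by parts give $|\int F(\la)\log d(\la+iy)\,d\la|\le C\|q\|^2$, uniformly for $0<y<1$. As $\log\alpha_q\ge0$, \eqref{entropy} follows from \eqref{alphad}.

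Finally let $\Re z\in I$ and $0<\Im z\le1$. Use \eqref{free} with the upper sign for $x>y$ and the lower sign for $x<y$. This shows that the convolution kernel of $R_0(z)$ is uniformly bounded in $L^\infty+L^2$. Thus
\[
\log|d(z)|\le\tfrac12\bigl\||q|^{1/2}R_0(z)|q|^{1/2}\bigr\|_\HS^2\le C\bigl(\|q\|_{L^1}^2+\|q\|^2\bigr),
\]
and \eqref{sup} follows from \eqref{alphad}.
\end{proof}

\begin{lemma}[Locality]\label{L:local}
Let $q,\tilde q\in C_c^\infty$ agree outside $[-b,b]$, and suppose that $\alpha_q,\alpha_{\tilde q}\le M$ on $A\subset I$. If $u\in L^2$ is supported in $[b+\ell,\infty)$ or in $(-\infty,-b-\ell]$, with $\ell>0$, then
\[
\bigl|\ip u{(\Sigma_q(1_A)-\Sigma_{\tilde q}(1_A))u}\bigr|\le CMe^{-2\pi\ell}\|u\|^2 .
\]
\end{lemma}

\begin{proof}
We treat the first case. For the second, exchange $V_+$ and $V_-$. By density we may take $u\in X$. Let $\delta=q-\tilde q$. From $V_\pm-\tilde V_\pm=V_\pm\delta\tilde V_\pm$ we get
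\[
\ip u{(S_q-S_{\tilde q})u}=\ip u{S_q\,\delta\tilde V_-u}+\ip{\delta V_-u}{S_{\tilde q}u}.
\]
Let $w_\la=\delta\tilde V_-(\la)u=\delta YR_{\tilde q}(\la+2\pi i)Y^{-1}u$. The resolvent maps $L^2$ boundedly into $L^\infty$, so for $\la\in I$,
\[
\|w_\la\|+\|\partial_\la w_\la\|\le C\|\delta Y\|\,\|Y^{-1}u\|\le Ce^{-2\pi\ell}\|u\|.
\]
Since $\rho(\la;\cdot)^{1/2}$ is a seminorm, Minkowski's inequality gives, for any $\la_0\in I$,
\[
\Bigl(\int_I\rho(\la;w_\la)\,d\la\Bigr)^{1/2}\le\|w_{\la_0}\|+\int_I\|\partial_\la w_\la\|\,d\la\le Ce^{-2\pi\ell}\|u\|.
\]
Now \eqref{Srho} and Cauchy--Schwarz bound the integral over $A$ of the first term. The second term is treated in the same way.
\end{proof}

\section{The Lax propagator}\label{S:U}

In this section $q$ is a regular solution. We have $1+|p(\xi)|\simeq(1+|\xi|)(1+f(\xi))$, so $p(D)$ has domain $\cD_1\subset H^2$. The rest of $P$ is of first order. Hence $P(t)$ is skew-adjoint on $\cD_1$, and is $C^1$ in $t$ as a map $\cD_1\to L^2$. By Kato's theorem \cite[Theorem X.70]{RS}, there are unitary operators $U(t)$ preserving $\cD_1$, with $U(0)=1$ and $\partial_tU(t)u=P(t)U(t)u$ for $u\in\cD_1$.

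\begin{lemma}\label{L:cov}
We have $L_{q(t)}=U(t)L_{q(0)}U(t)^*$. For bounded Borel $g$ supported in $I$,
\[
\Sigma_{q(t)}(g)=U(t)\Sigma_{q(0)}(g)U(t)^*\qquad\text{and}\qquad\nu_{q(t)}(g)=\nu_{q(0)}(g).
\]
\end{lemma}

\begin{proof}
Suppose that $Z(t)$ are operators on $L^2$, locally uniformly bounded, such that
\begin{equation}\label{weakLax}
\partial_t\ip u{Zv}=-\ip{Pu}{Zv}-\ip u{ZPv}\qquad(u,v\in\cG).
\end{equation}
Then $Z$ is weakly continuous, and the integrated form of \eqref{weakLax} extends by density to $u,v\in\cD_1$. So $\ip{Uu}{ZUv}$ has derivative zero, and $Z(t)=U(t)Z(0)U(t)^*$.

The resolvent $R_{q(t)}(z)$, $z\notin\R$, preserves $\cD_1$. By (B) it satisfies \eqref{weakLax}. This proves the first claim.

Next, $Y^{\pm1}\cG=\cG$. For $a=\pm2\pi i$ we have $p(\xi+a)-p(\xi)=2af(\xi)+a^2$. Therefore, on $\cG$,
\[
PY^{\pm1}=Y^{\pm1}P+(\pm4\pi L_q+4\pi^2i)Y^{\pm1}.
\]
Apply \eqref{weakLax} for the resolvent to $\ip u{V_\pm(\la)v}=\ip{Y^{\mp1}u}{R(\la\mp2\pi i)Y^{\pm1}v}$. The two extra terms cancel, because $(\mp4\pi L_q+4\pi^2i)^*=-(\pm4\pi L_q+4\pi^2i)$ and $L_q$ commutes with $R$. So the forms $V_\pm(\la)$, and hence $\Sigma_{q(t)}(g)$, satisfy \eqref{weakLax}. Here we use that $P\cG\subset X$.

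It remains to show that $\nu_{q(t)}(1_I)$ is locally bounded in $t$. For $0<\theta<1$ put $m_\theta=(e^{i\theta x}-1)/\theta$. The function $m_\theta q$ solves
\[
\partial_t(m_\theta q)=\partial_x(\Lambda-2)(m_\theta q)-2q'm_\theta q+[m_\theta,\partial_x(\Lambda-2)]q.
\]
The last term has $L^2$ norm at most $C\|q\|_{H^2}$, uniformly in $\theta$. By Gronwall's inequality and Fatou's lemma, $\|xq(t)\|$ is locally bounded. Hence so is $\|q(t)\|_{L^1}$. Now apply \eqref{sup} to smooth truncations of $q(t)$ and pass to the limit.
\end{proof}

By (A) and Lemma~\ref{L:basic}(b), it follows that $\sigma(L_{q(t)})$ is constant for every $L^2$ solution.

For $\la>0$, define real numbers $\mu(\la)$ and $\vel(\la)$ by
\begin{equation}\label{muv}
p'(\xi_j)-\mu f'(\xi_j)+\vel=0,\qquad j=1,2.
\end{equation}
Thus, when $q=0$, both plane waves of energy $\la$ have group velocity $\vel$ under the generator $P-i\mu L$. Since $f'(\xi_2)<0<f'(\xi_1)$, the functions $\mu$ and $\vel$ are well defined and real analytic. From $p'(\xi)=2f(\xi)-2\xi e^{-\xi}$ we get $p'(\xi_1)<p'(\xi_2)$. So $\mu<0$, and then $\vel\le-p'(\xi_1)\le-2\la+2/e$. In particular, $\vel$ is not constant.

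\begin{lemma}\label{L:prop}
Let $\la_0\in I$, $\mu=\mu(\la_0)$, $\vel=\vel(\la_0)$ and $0<\delta\le1$. Let $\Phi(0)$ be a unit vector with $L_{q(0)}$-spectral support in $[\la_0-\delta,\la_0+\delta]$, and put
\begin{equation}\label{Phi}
\Phi(t)=U(t)e^{-i\mu tL_{q(0)}}\Phi(0).
\end{equation}
Then for real $\theta$ with $|\theta|\le1$,
\[
\bigl|\partial_t\ip\Phi{e^{i\theta(x-\vel t)}\Phi}\bigr|\le C|\theta|\bigl(\delta+|\theta|+\|q(t)\Phi(t)\|\bigr).
\]
The constant depends only on $E$ and $I$.
\end{lemma}

\begin{proof}
The vector $\Phi(t)$ has $L_{q(t)}$-spectral support in the same interval. So it lies in $\cD_1$, and
\[
\|\Phi\|_\cD\le C,\qquad\|(f(D)-\la_0)\Phi\|\le\delta+\|q\Phi\|.
\]
It solves $\partial_t\Phi=(P-i\mu L_q)\Phi$. With $k=p-\mu f$, the derivative in question equals
\[
-i\ip\Phi{e^{i\theta(x-\vel t)}\,[b_\theta(D)-2\theta q]\,\Phi},\qquad b_\theta(\xi)=k(\xi+\theta)-k(\xi)+\theta\vel .
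\]
By \eqref{muv}, $k'+\vel$ vanishes at both real zeros of $f-\la_0$, and these zeros are simple. Also $|k'|+|k''|\le C(1+f)^2$. Therefore
\[
|b_\theta|\le C|\theta|\,(1+f)\,\bigl(|f-\la_0|+|\theta|(1+f)\bigr).
\]
Move the first factor $1+f(D)$ onto $e^{-i\theta x}\Phi$, which is bounded in $\cD$, and use Cauchy--Schwarz.
\end{proof}

\section{Weak limits are reflectionless}\label{S:refl}

We call $\phi\in L^2$ \emph{reflectionless} if, for each $u\in X$,
\begin{equation}\label{refl}
\pi|\ip u{S_\phi(\la)u}|\le\Im\ip u{R_\phi(\la+i0)u}\qquad\text{for a.e. }\la>0.
\end{equation}
This is \eqref{Srho} with $\alpha=1/|\mathfrak t|$ replaced by $1$.

\begin{prop}\label{P:refl}
Let $q$ be an $L^2$ solution, $t_n\to+\infty$ and $y_n\in\R$. If $q(t_n,\cdot+y_n)\rightharpoonup\phi$, then $\phi$ is reflectionless.
\end{prop}

\begin{proof}
By (A) there are regular solutions $q_n$ with
\[
\|q_n(0)-q_0\|+\|q_n(t_n)-q(t_n)\|\to0.
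\]
Then $\phi_n:=q_n(t_n,\cdot+y_n)\rightharpoonup\phi$. Passing to a subsequence, $y_n/t_n\to c\in[-\infty,\infty]$. The set $\{\la>0:\vel(\la)=c\}$ is discrete. So it suffices to prove \eqref{refl} on a compact interval $I$ disjoint from it. There is $c_0>0$ such that, for large $n$,
\begin{equation}\label{far}
|y_n-\vel(\la)t_n|\ge c_0t_n\qquad(\la\in I).
\end{equation}
In this proof $C$ may also depend on $c_0$.

\smallskip\emph{Step 1: good energies.} Fix $\eps\in(0,1)$. Let $\tilde q_n=(1-\chi)q_n(0)$, where $\chi\in C_c^\infty$ takes values in $[0,1]$ and equals $1$ on a large interval. By \eqref{entropy}, we can choose $\chi$ and $M\ge2$ so that the sets
\[
A_n=\{\la\in I:\ \alpha_{q_n(0)}(\la)\le M,\ \ \alpha_{\tilde q_n}(\la)\le1+\eps\}
\]
satisfy $|I\setminus A_n|\le\eps$ for large $n$. Along a subsequence, $1_{A_n}\to g$ weak-$*$ in $L^\infty$. Here $0\le g\le1_I$ and $\int_I(1-g)\le\eps$.

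By Lemmas~\ref{L:alpha} and~\ref{L:cov}, $\nu_{\phi_n}(1_{A_n})\le M$. For $u,v\in X$, the functions $\ip u{S_{\phi_n}(\la)v}$ converge boundedly to $\ip u{S_\phi(\la)v}$. Hence $\nu_\phi(g)\le M$, and $\Sigma_{\phi_n}(1_{A_n})\to\Sigma_\phi(g)$ in the weak operator topology. We claim that
\begin{equation}\label{claim}
\|\Sigma_\phi(g)\|\le1+\eps .
\end{equation}

Fix $0<\delta\le1$. Let $\varphi$ be a unit vector in the absolutely continuous subspace of $L_\phi$, with spectral support in $[\la_0-\frac\delta2,\la_0+\frac\delta2]$ for some $\la_0\in I$. We will show that
\begin{equation}\label{claim2}
|\ip\varphi{\Sigma_\phi(g)\varphi}|\le1+\eps+CM\delta^{1/2}.
\end{equation}
By Lemma~\ref{L:calc}, the self-adjoint operator $\Sigma_\phi(g)$ is the direct sum of its restrictions to finitely many subspaces of such vectors, and of a zero operator. So \eqref{claim2} bounds its norm, and letting $\delta\to0$ gives \eqref{claim}.

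\smallskip\emph{Step 2: a wave packet that avoids the potential.} Take a continuous $F$, supported in $[\la_0-\delta,\la_0+\delta]$ and equal to $1$ on $[\la_0-\frac\delta2,\la_0+\frac\delta2]$. Let $\varphi_n$ be the normalization of $F(L_{\phi_n})\varphi$. By strong resolvent convergence,
\begin{equation}\label{conv}
\varphi_n^s:=e^{-isL_{\phi_n}}\varphi_n\to e^{-isL_\phi}\varphi,\qquad\text{locally uniformly in }s\in\R.
\end{equation}
Let $\Phi^s_n(t)$ be the evolution \eqref{Phi} for the solution $q_n$ that has final value $\Phi^s_n(t_n)=\varphi_n^s(\cdot-y_n)$. Thus $\Phi_n^s(t)=W_n(t)\varphi_n^s$, where $W_n(t)$ is unitary and independent of $s$. By Lemmas~\ref{L:calc} and~\ref{L:cov}, for every $s$,
\begin{equation}\label{back}
\ip{\varphi_n}{\Sigma_{\phi_n}(1_{A_n})\varphi_n}=\ip{\Phi_n^s(0)}{\Sigma_{q_n(0)}(1_{A_n})\Phi_n^s(0)}.
\end{equation}

For $s_0>0$ let $\Gamma_n=s_0^{-1}\int_0^{s_0}\kb{\varphi_n^s}{\varphi_n^s}\,ds$. By \eqref{conv},
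\[
\lim_n\|\Gamma_n\|_\HS^2=s_0^{-2}\int_0^{s_0}\!\!\int_0^{s_0}|\ip\varphi{e^{i(s-s')L_\phi}\varphi}|^2\,ds\,ds' .
\]
The right side tends to zero as $s_0\to\infty$, by the Riemann--Lebesgue lemma. The operator $B=q_n(t)1_{[\la_0-1,\la_0+1]}(L_{q_n(t)})$ has $\|B\|_\HS\le C$ by \eqref{HS}. So for all $t$,
\[
\frac1{s_0}\int_0^{s_0}\|q_n(t)\Phi_n^s(t)\|^2ds=\tr\bigl(B^*B\,W_n(t)\Gamma_nW_n(t)^*\bigr)\le C\|\Gamma_n\|_\HS .
\]
Fix $s_0$ so that this is at most $\delta^2$ for large $n$. Averaging in $t$, we find $s_n\in[0,s_0]$ such that $\Phi_n:=\Phi_n^{s_n}$ satisfies
\begin{equation}\label{avoid}
\int_0^{t_n}\|q_n(t)\Phi_n(t)\|\,dt\le\delta\,t_n .
\end{equation}

\emph{Step 3: the packet starts far from the origin.} Let $b_n=y_n-\vel(\la_0)t_n$ and $|\theta|\le4/|b_n|$. By \eqref{conv}, the sequence $\varphi_n^{s_n}$ is precompact. Hence
\[
\ip{\Phi_n(t_n)}{e^{i\theta(x-y_n)}\Phi_n(t_n)}\to1,
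\]
uniformly for such $\theta$. By \eqref{far}, $|\theta|t_n\le4/c_0$. Integrating Lemma~\ref{L:prop} over $[0,t_n]$ and using \eqref{avoid}, we get
\[
\bigl|1-\ip{\Phi_n(0)}{e^{i\theta(x-b_n)}\Phi_n(0)}\bigr|\le C\delta+o(1).
\]
Average over $\theta$. Since $1-\frac{\sin\tau}\tau$ is nonnegative, and at least $\frac12$ for $|\tau|\ge2$, we obtain
\[
\|\Phi_n(0)-u_n\|^2\le C\delta+o(1),\qquad u_n:=1_{\{|x-b_n|\le|b_n|/2\}}\Phi_n(0).
\]
As $|b_n|\to\infty$, Lemmas~\ref{L:local} and~\ref{L:alpha} give
\[
|\ip{u_n}{\Sigma_{q_n(0)}(1_{A_n})u_n}|\le\|\Sigma_{\tilde q_n}(1_{A_n})\|+o(1)\le1+\eps+o(1).
\]
Since $\|\Sigma_{q_n(0)}(1_{A_n})\|\le M$, the right side of \eqref{back} with $s=s_n$ has modulus at most $1+\eps+CM\delta^{1/2}+o(1)$. The left side tends to $\ip\varphi{\Sigma_\phi(g)\varphi}$. This proves \eqref{claim2}, and hence \eqref{claim}.

\smallskip\emph{Step 4: conclusion.} For Borel $A\subset I$ and $u\in X$, Lemma~\ref{L:calc} and \eqref{claim} give
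\[
\Bigl|\int_Ag(\la)\ip u{S_\phi(\la)u}\,d\la\Bigr|\le(1+\eps)\|1_A(L_\phi)u\|^2 .
\]
As $\eps\to0$ we have $g\to1$ in $L^1(I)$. Thus $|\ip u{S_\phi(\la)u}|$ is bounded a.e.\ on $I$ by the density of the spectral measure of $u$. This is \eqref{refl}.
\end{proof}

\section{Rigidity}\label{S:rigid}

\begin{prop}\label{P:rigid}
Let $\phi\in L^2$ be reflectionless. If $L_\phi$ has no negative eigenvalue, then $\phi=0$. If it has exactly one, $\la(\kappa)$, with normalized eigenfunction $\psi$, then $\phi=Q_\kappa(\cdot-x_0)$ with $x_0=\int x|\psi|^2dx$.
\end{prop}

\begin{proof}
All forms refer to the potential $\phi$. Put $\mathcal M=R-\frac12(V_++V_-)$. Then
\begin{equation}\label{NM}
N_\pm=\mathcal M\pm\pi iS_\phi,\qquad\mathcal M(\bar z)=\mathcal M(z)^* .
\end{equation}

\emph{Step 1: for each $u\in X$, we have $\Re\ip u{\mathcal M(\la+i0)u}=0$ for a.e.\ $\la>0$.}
First we show that $S_\phi(\la)$ has rank at least two for almost every $\la$. Let $\la\to-\infty$, and let $\zeta\in\bS^+$ be its preimage. Then $\Im\zeta\to\pi$ and $f'(\zeta)=\zeta-\la\sim|\la|$. By \eqref{free} and \eqref{large}, the form
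\[
2\pi|\la|\,e^{-ix\Re\zeta}S_\phi(\la)e^{ix\Re\zeta}
\]
converges to the one with kernel $2\cosh(\pi(x-y))$, which has rank two. So there are $u_1,u_2\in X$ for which $\det[\ip{u_j}{S_\phi(\la)u_k}]$ is not identically zero. This function is real analytic on $\R$, so it is nonzero almost everywhere.

Restrict all forms to the span of $u,u_1,u_2$. For a.e.\ $\la>0$ the matrices $N_\pm(\la+i0)$ exist. They have rank at most one by Lemma~\ref{L:rank}. Their imaginary parts $\Im R(\la+i0)\pm\pi S_\phi(\la)$ are nonnegative by \eqref{refl}.

A matrix $\kb ab$ with $a,b$ linearly independent does not have nonnegative imaginary part: test it on a vector $v$ with $\ip va=-i$ and $\ip bv=1$. Hence $N_\pm(\la+i0)=c_\pm\kb{a_\pm}{a_\pm}$ with $c_\pm\in\C$. The difference $N_+-N_-=2\pi iS_\phi$ has rank two, so $a_+$ and $a_-$ are independent. The difference is also anti-Hermitian, so $\Re c_\pm=0$. The claim follows.

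\smallskip\emph{Step 2: continuation across the continuous spectrum.}
Let $H(z)=\ip u{R(z)u}$. This is a Herglotz function with $|H(z)|\le\|u\|^2/\Im z$. By Step 1 there is $C_0$ with $|\Re H(\la+i0)|<C_0$ a.e.\ on $I$. The bounded harmonic function $\arg(H+C_0)$ then has boundary values at most $\pi/2$ on $I$. So it is at most $\pi/2+O(\Im z)$ near interior points of $I$. With the bound on $|H|$, this shows that $\Re H$ is bounded below there. Using $\arg(H-C_0)$ in the same way, it is bounded above.

Thus $\Re\ip u{\mathcal M(z)u}$ is harmonic, is locally bounded up to $(0,\infty)$, and has boundary values zero a.e. By Schwarz reflection, $\ip u{\mathcal M(z)u}$ is continuous up to $(0,\infty)$ from above, with purely imaginary boundary values. By \eqref{NM} and polarization, $\mathcal M(\la+i0)=-\mathcal M(\la-i0)$. Therefore
\[
N_+(\la\pm i0)=-N_-(\la\mp i0)\qquad\text{for all }\la>0 .
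\]
Define $N(\zeta)=\pm N_\pm(f(\zeta))$ for $\zeta\in\bS^\pm$. By Morera's theorem, $N$ extends analytically across $\R\setminus\{0\}$. (By uniform boundedness, weak analyticity of these forms is the same as norm analyticity.)

\smallskip\emph{Step 3: rationality.}
Consider the form $K=e^{-i\zeta x}N(\zeta)e^{i\zeta x}$ on $C_c^\infty$. Estimates below refer to its value on a fixed pair of test functions. We have $f(\zeta-2\pi i)=f(\zeta)-2\pi i$ and, directly from the definitions,
\[
N_-(z-2\pi i)=-YN_+(z)Y^{-1}.
\]
So $K$ has period $2\pi i$ in $\zeta$. It is therefore a meromorphic function of $w=e^{-\zeta}$ on $\C\setminus\{0,1\}$. If there is no negative eigenvalue, it has no poles there. Otherwise its only poles there are simple ones at $w_1=e^{-\xi-i\kappa}$ and $\bar w_1$, with $\xi$ as in \eqref{root}.

Let $\zeta\in\bS^+$. By Koebe's theorem, the distance from $f(\zeta)$ to the two omitted rays is at least
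\[
\tfrac14|f'(\zeta)|\operatorname{dist}(\zeta,\partial\bS^+)=\tfrac14|1-w||\Arg w|.
\]
Bounding the two resolvents in $N_+$ by the spectral theorem, we get
\[
|K(w)|\le\frac C{|1-w||\Arg w|}\qquad\text{for $w$ near $0$, $1$ or $\infty$}.
\]
The function $|K|^{1/2}$ is subharmonic and $|\Arg w|^{-1/2}$ is locally integrable. Averaging over discs of radius $|w|/2$ gives $K=O(1)$ at $0$ and $K=O(1/|w|)$ at $\infty$. Averaging over discs of radius $|w-1|/2$ gives $K=O(|w-1|^{-2})$ at $1$.

The pole at $w=1$ is at most simple. Indeed, $f(\zeta)\sim\zeta^2/2$, so $f(\zeta)K$ has a limit as $\zeta\to0$. Along the curve in $\bS^\pm$ on which $f(\zeta)<0$, this limit is $\mp\Pi$, where $\Pi$ is the projection onto $\ker L_\phi$. Hence the limit is zero.

So $(1-w)K$ is regular at $0$, $1$ and $\infty$. To find its value at $\infty$, let $f(\zeta)\to-\infty$. Since $f'(\zeta)=1-w$, \eqref{free} and \eqref{large} show that this value is $i\kb{\mathbf 1}{\mathbf 1}$, where $\mathbf 1$ is the constant function.

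\smallskip\emph{Step 4: identification.}
Suppose there is no negative eigenvalue. By Liouville's theorem, $N_+(z)=\frac i{f'(\zeta)}\kb{e_\zeta}{e_{\bar\zeta}}$. Then \eqref{left} gives $\ip{e_{\bar\zeta}}{(L_\phi-z)v}=0$ for $v\in\cG$. The same holds for $L_0$. So $\ip{e_{\bar\zeta}}{\phi v}=0$ for all $v\in\cG$, and $\phi=0$.

Suppose there is one eigenvalue. Put $a_\pm=e^{-i\xi x\pm\kappa x}\psi$. Computing the residues, we find nonzero constants $\gamma_1,\gamma_2$ such that
\[
(1-w)K=i\kb{\mathbf 1}{\mathbf 1}+\frac{\gamma_1}{w-w_1}\kb{a_+}{a_-}+\frac{\gamma_2}{w-\bar w_1}\kb{a_-}{a_+}.
\]
If $\mathbf 1,a_+,a_-$ were linearly independent, this form would have rank three, contradicting Lemma~\ref{L:rank}. Since $a_+$ and $a_-$ are independent, $\mathbf 1=\beta_+a_++\beta_-a_-$ for some constants $\beta_\pm$. Both are nonzero because $\psi\in L^2$. Hence, up to a constant factor,
\[
\psi=e^{i\xi x}\sech\vartheta,\qquad\vartheta=\kappa(x-x_0)-i\gamma,\qquad x_0,\gamma\in\R .
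\]
Using $e^{-D}\psi=\psi(\cdot+i)$ and \eqref{root}, we compute
\[
\phi=\frac{(L_0-\la(\kappa))\psi}\psi=i\kappa\bigl[\tanh\vartheta-\tanh(\vartheta+i\kappa)\bigr]=\frac{2\kappa\sin\kappa}{\cosh(2\vartheta+i\kappa)+\cos\kappa}.
\]
Since $\phi$ is real, $\gamma\in\frac\kappa2+\frac\pi2\mathbb Z$. An odd multiple of $\frac\pi2$ would give $\psi$ a pole at $x_0+\frac i2$, which is impossible for $\psi\in\cD$. So $\phi=Q_\kappa(\cdot-x_0)$, and $|\psi|^2$ is even about $x_0$.
\end{proof}

\section{The motion of bound states}\label{S:bound}

\begin{prop}\label{P:speed}
In the setting of Theorem~\ref{T}, for each $j$ there is $\beta>0$ such that
\begin{equation}\label{exp}
\sup_t\|e^{\beta|x-x_j(t)|}\psi_j(t)\|<\infty .
\end{equation}
Moreover, $x_j(t)/t\to c(\kappa_j)$ as $t\to+\infty$.
\end{prop}

We will follow the tail of $\psi_j$ along lines of speed $c(\kappa_j)$, on most of which the potential is usually small. The next lemma controls the tail there. Let $L_q\psi=\la\psi$ with $\la<0$, and let $\xi$ be as in \eqref{root}. Put $u=e^{-x^2/2}\psi$ and
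\[
\mathcal E(q,\psi)=-4\int x\bigl[\Im(\bar uu')-\xi|u|^2\bigr]dx-2\int q\,(|u|^2)'\,dx .
\]

\begin{lemma}\label{L:tail}
Let $\la$ range over a compact subset of $(-\infty,0)$. For each $\eta>0$ there is $\ell>0$ such that, for all such $q$ and $\psi$,
\[
|\mathcal E(q,\psi)|\le\Bigl(\eta+\ell\int_{-\ell}^\ell q^2\,dx\Bigr)\|u\|^2 .
\]
\end{lemma}

\begin{proof}
We first prove a Harnack-type inequality. The function $u\in\cD$ solves
\[
Du+e^{ix-1/2}e^{-D}u=G,\qquad G:=(1+\la+q+ix)u .
\]
The Fourier transform of the left side at frequency $k$ is $k\hat u(k)+e^{1/2-k}\hat u(k-1)$. For every $\eps>0$ we have $\|k\hat u\|_{L^2(k<0)}\le\eps\|e^{-D}u\|+C_\eps\|u\|$. So the region $k<0$ gives $\|e^{-D}u\|\le C(\|G\|+\|u\|)$. The equation then gives the same bound for $\|Du\|$. Since $\|qu\|\le\eps\|Du\|+C_\eps\|u\|$, we obtain
\begin{equation}\label{H1}
\|u\|_\cD\le C\|(1+|x|)u\| .
\end{equation}

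Let $\chi(x)=\pi^{-1/2}\int_{-\infty}^xe^{-y^2}dy$, an entire function, and put
\[
g=(L_q-\la)(\chi\psi)=-i\chi'\psi+\bigl(\chi(x+i)-\chi(x)\bigr)e^{-D}\psi .
\]
The coefficients on the right are $O(e^{-x^2})$, so $\|g\|_X\le C\|u\|_\cD$. The functions $Y^{-1}\chi\psi$ and $Y(1-\chi)\psi$ belong to $\cD$. So \eqref{left} gives $V_-(\la)g=\chi\psi$ and $V_+(\la)g=-(1-\chi)\psi$. Therefore
\begin{equation}\label{repro}
\psi=2\pi iS_q(\la)g,\qquad\text{and so}\qquad\|\psi\|_{X'}\le C\|u\|_\cD .
\end{equation}
Also $\|(1+|x|)u\|\le\eps\|\psi\|_{X'}+C_\eps\|u\|$. Combining this with \eqref{H1} and \eqref{repro} gives
\begin{equation}\label{Harnack}
\|\psi\|_{X'}+\|u\|_\cD+\|g\|_X\le C\|u\| .
\end{equation}
In particular, $|\mathcal E|\le C\|u\|^2$.

Suppose the lemma fails for some $\eta$ and each $\ell=n$, with counterexamples $q_n,\la_n,\psi_n$ normalized by $\|u_n\|=1$. Then $|\mathcal E(q_n,\psi_n)|>\eta$ and $\int_{-n}^nq_n^2\le C/n$. So $q_n\to0$ in $L^2_{\rm loc}$ and weakly in $L^2$. Along a subsequence, $\la_n\to\la=\la(\kappa)$ and $g_n\rightharpoonup g$ in $X$. By \eqref{repro} and strong resolvent convergence, $\psi_n\rightharpoonup\psi:=2\pi iS_0(\la)g$ in $X'$. By \eqref{free},
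\[
\psi=e^{i\xi x}(c_1e^{\kappa x}+c_2e^{-\kappa x}).
\]
For such a function, $\Im(\bar\psi\psi')-\xi|\psi|^2$ is constant.

Let $u=e^{-x^2/2}\psi$. By \eqref{Harnack}, $u_n\rightharpoonup u$ in $H^1$, $u_n\to u$ uniformly, and $xu_n\to xu$ in $L^2$. So the first integral in $\mathcal E(q_n,\psi_n)$ tends to a multiple of $\int xe^{-x^2}dx=0$. The second is $O(\|q_nu_n\|)$, which tends to zero. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:speed}]
For \eqref{exp} we use the Combes--Thomas argument. For real $\theta$,
\[
e^{-i\theta x}L_qe^{i\theta x}=L_q+f(D+\theta)-f(D).
\]
The perturbation is analytic in $\theta\in\C$, and is $O(|\theta|)$ as a map $\cD\to L^2$. The spectrum of $L_{q(t)}$ does not depend on $t$. Hence the Riesz projection for a fixed small circle around $\la(\kappa_j)$ is analytic and bounded on a disc $|\theta|<2\beta$, uniformly in $t$. For real $\theta$ it equals $e^{-i\theta x}\kb{\psi_j}{\psi_j}e^{i\theta x}$. Testing against compactly supported functions and continuing to $\theta=i\beta$ gives
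\[
\sup_t\|e^{\beta(x-x_j)}\psi_j\|\,\|e^{-\beta(x-x_j)}\psi_j\|<\infty .
\]
Each factor is at least $1$ by Jensen's inequality. This proves \eqref{exp}.

For the speed, first let $q$ be regular, and let $\psi(t)=U(t)\psi(0)$ be a normalized eigenfunction with eigenvalue $\la=\la(\kappa)$. Since $P=2iDL_q-iD^2+q'+i(\Lambda q)$, we have
\[
\partial_t|\psi|^2=2\la(|\psi|^2)'-2\bigl(\Im(\bar\psi\psi')\bigr)'+2q'|\psi|^2 .
\]
Let $m(t,y)=\int e^{-(x-y)^2}|\psi(t,x)|^2dx>0$ and $c=c(\kappa)$. By \eqref{root}, $2\la+c=2\xi$. Integration by parts then gives
\[
(\partial_t+c\,\partial_y)m=\mathcal E\bigl(q(t,\cdot+y),\psi(t,\cdot+y)\bigr).
\]
By Lemma~\ref{L:tail},
\begin{equation}\label{logm}
|(\partial_t+c\,\partial_y)\log m|\le\eta+\ell\int_{|x-y|\le\ell}q(t,x)^2dx .
\end{equation}
Integrate along the lines $y+ct$ and average over $y\in[0,b]$, where $b=2\ell^2E^2/\eta$. This gives
\begin{equation}\label{avg}
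\frac1b\int_0^b\log\frac{m(T,y+cT)}{m(0,y)}\,dy\ge-2\eta T\qquad(T>0).
\end{equation}
The number $b$ is uniform for $\la$ near $\la(\kappa_j)$. Isolated simple eigenvalues and their projections depend continuously on $q\in L^2$. So by (A), \eqref{avg} also holds for our $L^2$ solution, with $\psi=\psi_j$ and $c=c(\kappa_j)$.

By \eqref{exp}, $\log m(T,y)\le-2\beta|y-x_j(T)|+O(1)$. Thus \eqref{avg} gives
\[
\beta|x_j(T)-cT|\le\eta T+C_\eta,
\]
with $C_\eta$ independent of $T$. As $\eta$ is arbitrary, $x_j(T)/T\to c$.
\end{proof}

\section{Proof of the main results for (ILW)}\label{S:end}

Write $Q_j=Q_{\kappa_j}$ and $c_j=c(\kappa_j)$. The speeds $c_j$ are strictly decreasing in $j$. For finite $J\le J_*$ put
\[
r^J(t)=q(t)-\sum_{j\le J}Q_j(\cdot-x_j(t)).
\]

\subsection*{All weak limits}
Let $t_n\to\infty$ and $y_n\in\R$. Pass to a subsequence along which $q(t_n,\cdot+y_n)\rightharpoonup\phi$, and along which $x_j(t_n)-y_n$ has a limit $b_j\in[-\infty,\infty]$ for every $j$. By Proposition~\ref{P:speed}, at most one $b_j$ is finite.

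By strong resolvent convergence, the negative spectrum of $L_\phi$ is contained in that of $L_{q_0}$. Moreover, the spectral projection of $L_\phi$ at $\la(\kappa_j)$ is the strong limit of the projections onto $\psi_j(t_n,\cdot+y_n)$. If $b_j$ is infinite, this limit is zero by \eqref{exp}. If $b_j$ is finite, then \eqref{exp} and the $H^1$ bound on $\psi_j$ give compactness. The limit is then the projection onto an eigenfunction with center $b_j$.

Propositions~\ref{P:refl} and~\ref{P:rigid} now give
\begin{equation}\label{dich}
\phi=Q_j(\cdot-b_j)\ \text{ if $b_j$ is finite},\qquad\phi=0\ \text{ if no $b_j$ is finite}.
\end{equation}
By (C), the convergence holds in $L^2_{\rm loc}$. In particular, $q(t,\cdot+x_j(t))\to Q_j$ in $L^2_{\rm loc}$ and weakly in $L^2$. Since $y_n$ was arbitrary and the $L^2$ norm is conserved, we obtain
\begin{gather}
\limsup_{t\to\infty}\|r^J(t)\|_\ul\le\sup_{j>J}\|Q_j\|,\label{r1}\\
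\lim_{t\to\infty}\|r^J(t)\|^2=\|q_0\|^2-\sum_{j\le J}\|Q_j\|^2.\label{r2}
\end{gather}
An empty supremum is zero. By \eqref{r2}, $\sum_j\|Q_j\|^2\le\|q_0\|^2$.

\subsection*{No radiation travels to the right}
Let $\eta\in C_c^\infty(0,\infty)$ be real and $\chi(x)=\int_{-\infty}^x\eta^2$. Put $\chi_T=\chi(\cdot/T)$ and $\eta_T=\eta(\cdot/T)$. We show that
\begin{equation}\label{r3}
\limsup_{T\to\infty}\int\chi_T\,r^J(T)^2dx\le\sum_{j>J}\chi(c_j)\|Q_j\|^2 .
\end{equation}

The equation reads $\partial_tq=i\Omega(D)q-(q^2)'$, where $\Omega(k)=k^2\coth\frac k2-2k$. Here $\Omega'\ge0$, $1+\Omega'(k)\simeq1+|k|$, and $\Omega''$ is bounded. Schur's test in Fourier variables gives
\[
i[\chi_T,\Omega(D)]=-T^{-1}\eta_T\Omega'(D)\eta_T+O(T^{-2})
\]
in operator norm. So regular solutions satisfy
\begin{equation}\label{kato}
\int\chi_Tq(T)^2\le\int\chi_Tq(0)^2+\int_0^1\mathcal F_T(q(\tau T))\,d\tau+\frac CT,
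\end{equation}
where
\[
\mathcal F_T(q)=\tfrac43\int q\,(\eta_Tq)^2-\ip{\eta_Tq}{\Omega'(D)\eta_Tq}.
\]
We set $\mathcal F_T(q)=-\infty$ if $\eta_Tq\notin H^{1/2}$.

The cubic term is at most $CE\|\eta_Tq\|_{L^4}^2\le C\|\eta_Tq\|_{H^{1/2}}$. Hence
\begin{equation}\label{coerce}
\mathcal F_T(q)\le C-C^{-1}\|\eta_Tq\|_{H^{1/2}}^2 .
\end{equation}
It follows that $\mathcal F_T$ is upper semicontinuous on $L^2$. Indeed, if $q_n\to q$ and $\mathcal F_T(q_n)$ is bounded below, then $\eta_Tq_n$ converges weakly in $H^{1/2}$ and strongly in $L^4$. By (A) and Fatou's lemma, \eqref{kato} holds for all $L^2$ solutions.

Fix $\tau\in(0,1]$. We claim that
\begin{equation}\label{flux}
\limsup_{T\to\infty}\mathcal F_T(q(\tau T))\le\sum_j\eta(c_j\tau)^2\Bigl[\tfrac43\int Q_j^3-\ip{Q_j}{\Omega'(D)Q_j}\Bigr].
\end{equation}
Only finitely many terms are nonzero, since $c_j\to0$ if $J_*=\infty$. By \eqref{coerce}, we need only consider sequences $T\to\infty$ along which $g_T=\eta_Tq(\tau T)$ is bounded in $H^{1/2}$. Then $g_T(\cdot+x_j(\tau T))\to\eta(c_j\tau)Q_j$ weakly in $H^{1/2}$ and strongly in $L^2_{\rm loc}$. The centers separate and $\Omega'\ge0$, so
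\[
\liminf\ip{g_T}{\Omega'(D)g_T}\ge\sum_j\eta(c_j\tau)^2\ip{Q_j}{\Omega'(D)Q_j}.
\]
For the cubic term, write $q=\sum_{j\le J'}Q_j(\cdot-x_j)+r^{J'}$. Summing over unit intervals gives
\[
\Bigl|\int r^{J'}g_T^2\Bigr|\le C\|r^{J'}\|_\ul\|g_T\|^2_{H^{1/2}}.
\]
Using \eqref{r1} and letting $J'\to J_*$, we get $\int qg_T^2\to\sum_j\eta(c_j\tau)^2\int Q_j^3$. This proves \eqref{flux}.

The bracket in \eqref{flux} is the value of $\partial_t\int xq^2$ for the solution $Q_j(x-c_jt)$. So it equals $c_j\|Q_j\|^2$. Also $\int_0^1c_j\eta(c_j\tau)^2d\tau=\chi(c_j)$ and $\int\chi_Tq_0^2\to0$. Fatou's lemma in \eqref{kato} therefore gives
\[
\limsup_{T\to\infty}\int\chi_Tq(T)^2\le\sum_j\chi(c_j)\|Q_j\|^2 .
\]
Expanding the square shows that $\int\chi_T[q(T)^2-r^J(T)^2]\to\sum_{j\le J}\chi(c_j)\|Q_j\|^2$. This proves \eqref{r3}.

\begin{proof}[Proof of Theorem~\ref{T} for \textup{(ILW)}]
The claims on eigenvalues and speeds were proved in Lemma~\ref{L:rank}, Section~\ref{S:U} and Proposition~\ref{P:speed}. Choose $\chi$ with $0\le\chi\le1$ and $\chi=1$ on $[\eps,\infty)$. Then \eqref{r3} gives
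\begin{equation}\label{r4}
\limsup_{t\to\infty}\|r^J(t)\|_{L^2(x>\eps t)}^2\le\sum_{j>J}\|Q_j\|^2 .
\end{equation}
Since $\|Q_\kappa\|_{H^1}\le C_{\kappa_1}\|Q_\kappa\|$ for $\kappa\le\kappa_1$, we also have
\begin{equation}\label{r5}
\lim_{t\to\infty}\Bigl\|\sum_{j\le J}Q_j(\cdot-x_j(t))\Bigr\|_{H^1}\le C_{\kappa_1}\|q_0\| .
\end{equation}
If $J_*<\infty$, take $J(t)=J_*$. Otherwise choose $T_J\uparrow\infty$ so that, for all $t\ge T_J$, the relations \eqref{r1}, \eqref{r2}, \eqref{r5}, and \eqref{r4} with $\eps=1/J$, hold without the limits up to an error $1/J$. Put $J(t)=J$ on $[T_J,T_{J+1})$. This gives (i)--(iii).

If $q_0\in H^1$, then $r(t)$ is bounded in $H^1$ by (A) and \eqref{r5}. So $\|r\|_{L^\infty}^2\le C\|r\|_\ul\|r\|_{H^1}\to0$, and interpolation gives (iv).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
Integrating the traveling wave equation gives $\|Q_\kappa\|^2=c(\kappa)\int Q_\kappa=2\kappa\,c(\kappa)$. So (a) follows from (iii).

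For (b), \eqref{dich} shows that the negative eigenvalues of $L_{q_*}$ are exactly those of its $J$ solitons. Also $\|q_*\|^2$ is the sum of their squared norms. Let $q_0\to q_*$. By norm resolvent convergence, $\kappa_1,\dots,\kappa_J$ converge to the parameters of $q_*$, and any further eigenvalues tend to zero. So the right side of \eqref{r2} tends to zero, and eventually $c_j<\eps/2$ for all $j>J$. Now use \eqref{r3} with $\eta$ supported in $(\eps/2,\eps)$.
\end{proof}

\section{The Korteweg--de Vries equation}\label{S:KdV}

We go through the proof in order and replace each step that is specific to (ILW).

\subsection*{Section~\ref{S:pre}}
Take $f(\zeta)=\zeta^2$, $p(\xi)=4\xi^3$ and $P=ip(D)-3i(Dq+qD)$. Take $\cD=H^2$, $\cD_1=H^3$, $\cG=C_c^\infty$ and $\bS^\pm=\{\pm\Im\zeta>0\}$. Lemma~\ref{L:basic} is unchanged. Fact (A) holds by \cite{Bo}, and (B) is Lax's identity.

For (C), recall from \cite{KVZ} that, for $K$ large depending on $E$, the quantity
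\[
-8K^3\log{\det}_2\bigl(1-R_0(-K^2)q\bigr)=\int\frac{4K^2|\hat q(k)|^2}{k^2+4K^2}\,dk+O(K^{-3/2})
\]
is conserved. Here the Fourier transform is unitary. Subtracting from $\|q\|^2$ shows that $\int k^2(k^2+4K^2)^{-1}|\hat q|^2dk$ is conserved up to $O(K^{-3/2})$. This gives equicontinuity.

\subsection*{Sections~\ref{S:V} and~\ref{S:cpt}}
Let $X$ be the space of compactly supported $L^2$ functions, and let $X'=L^2_{\rm loc}$. Let $s(x,y;z)$ solve $(L_q-z)s=0$ in $x$, with $s=0$ and $\partial_xs=1$ at $x=y$. Let $V_+$ and $V_-$ have kernels $1_{x<y}\,s$ and $-1_{x>y}\,s$, respectively.

By the Volterra series, these kernels are entire in $z$, locally bounded, and continuous under weak convergence of $q$. They satisfy $V_+(\la)^*=V_-(\la)$, the resolvent identity, and \eqref{left} for $v\in\cG$. The formula $R_0-V_\pm^0=\pm\frac i{2\zeta}\kb{e_\zeta}{e_{\bar\zeta}}$ replaces \eqref{free}. The classical Jost--Pais formula \cite{JP} is \eqref{JP} with the numerator $d(z-2\pi i)$ replaced by $1$.

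The proofs of Lemmas~\ref{L:rank}, \ref{L:calc} and~\ref{L:alpha} now apply as written. For \eqref{sup}, the free kernel is simply bounded. In Lemma~\ref{L:local} the left side is zero, since $s(x,y;z)$ depends only on the potential between $x$ and $y$.

\subsection*{Sections~\ref{S:U} and~\ref{S:refl}}
For a regular solution, $V_\pm(z)$ is the inverse of $L_q-z$ on smooth functions that vanish near $\pm\infty$. The differential operator $P$ preserves this class. So $\partial_tV_\pm=[P,V_\pm]$ on $\cG$, which is \eqref{weakLax}. The rest of the proof of Lemma~\ref{L:cov} is unchanged, with $-\partial_x^3$ and $6q'$ in place of $\partial_x(\Lambda-2)$ and $2q'$.

Equation \eqref{muv} gives $\mu=0$ and $\vel=-12\la$. Lemma~\ref{L:prop} holds with $6\theta q$ in place of $2\theta q$ in its proof. Proposition~\ref{P:refl} uses only these lemmas.

\subsection*{Section~\ref{S:rigid}}
The form $S_\phi(\la)$ is analytic in $\la$ and has rank two for every $\la$. So Steps 1 and 2 apply, and $N(\zeta)$ is meromorphic on $\C\setminus\{0\}$. We replace Steps 3 and 4 as follows.

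The kernel of $N(\zeta)$ has the form $\sum_{j,k=1}^2n_{jk}(\zeta)\theta_j(x)\theta_k(y)$, where $\theta_1,\theta_2$ is a fundamental system for $L_\phi-\zeta^2$ that is entire in $\zeta$. Testing against two suitable functions shows that the $n_{jk}$ are meromorphic on $\C\setminus\{0\}$. Let $g(x;z)$ be the diagonal Green's function of $L_\phi$. The kernels $V_\pm$ vanish on the diagonal. So for fixed $x$, the odd function
\[
n(\zeta)=\pm g(x;\zeta^2),\qquad\zeta\in\bS^\pm,
\]
is meromorphic on $\C\setminus\{0\}$.

As $g$ is Herglotz in $z$, we have $|g|\le C(1+|z|)^2/|\Im z|$. Averaging $|n|^{1/2}$ over discs of radius $|\zeta|/2$ shows that $n$ grows polynomially at $\infty$ and is $O(|\zeta|^{-2})$ at $0$. Hence $n$ is rational. By oddness, its pole at $0$ is at most simple. Also $g(x;-K^2)\sim1/(2K)$ as $K\to\infty$. Using the residue at the eigenvalue, we conclude that
\[
g(x;\zeta^2)=\frac i{2\zeta}\Bigl(1-\frac{2\kappa\psi(x)^2}{\zeta^2+\kappa^2}\Bigr),\qquad\Im\zeta>0 .
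\]
Here $\psi$ is chosen real, and the second term is absent if there is no eigenvalue.

Being a product of two solutions, $g$ satisfies $g'''=-4(\phi+z)g'-2\phi'g$ in distributions. If there is no eigenvalue, this gives $\phi'=0$, so $\phi=0$. Otherwise, comparing powers of $z$ gives $\phi=4\kappa\psi^2$. Then $\psi''=\kappa^2\psi-4\kappa\psi^3$. The nonzero $H^1$ solutions of this ODE satisfy $\psi^2=\frac\kappa2\sech^2(\kappa(x-x_0))$. So $\phi=Q_\kappa(\cdot-x_0)$.

\subsection*{Section~\ref{S:bound}}
The proof of \eqref{exp} is unchanged. For regular solutions, eigenfunctions evolve by $\partial_t\psi=(4\la-2q)\psi'+q'\psi$. With $c=-4\la$ and $\omega=e^{-(x-y)^2}$, this gives
\[
(\partial_t+c\,\partial_y)m=-\int q\,\bigl[2\omega'|\psi|^2+4\omega(|\psi|^2)'\bigr]dx .
\]
Local elliptic regularity and Gronwall's inequality for the eigenvalue ODE give
\[
|\psi(x)|+|\psi'(x)|\le Ce^{C|x-y|}m(t,y)^{1/2}.
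\]
So $|(\partial_t+c\,\partial_y)\log m|\le C\int e^{-|x-y|}|q|\,dx$. This implies \eqref{logm}, and the rest of the proof of Proposition~\ref{P:speed} is unchanged.

\subsection*{Section~\ref{S:end}}
Now $\Omega(k)=k^3$. Kato's identity
\[
\partial_t\int\chi_Tq^2=\int\bigl[-3\chi_T'(q')^2+\chi_T'''q^2+4\chi_T'q^3\bigr]dx
\]
gives \eqref{kato}, with the coefficient $\frac43$ replaced by $4$. The remaining arguments apply with this change and with $H^1$ in place of $H^{1/2}$. This proves Theorem~\ref{T} and Corollary~\ref{C}(b) for (KdV). \qed

\end{document}
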